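\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bz}{\mathbf z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\maj}{\mathrel{\triangleleft}}

\begin{document}

\title{Infinite Bose and Fermi gases in the continuum\\ and their time evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
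\maketitle

\begin{abstract}
Nonrelativistic bosons or fermions in $\R^d$, $d\le3$, interacting through a smooth superstable pair potential of finite range are considered. We prove that their dynamics has a thermodynamic limit at positive density, for all times. There is no ultraviolet cutoff, no smallness condition and no equilibrium assumption. We introduce a class of states of the infinite gas, called tempered, in which the von Neumann equation has a unique global solution. This solution is the limit of evolutions of finitely many particles, with an error which decays faster than any power of the size of the system. We also construct the evolved observables in the GNS representation of every tempered state.
\end{abstract}

\section{Introduction}

Given a pair potential $w$ on $\R^d$, a gas of bosons or fermions is described on the Fock space by the Hamiltonian
\begin{equation}\label{H}
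H=\frac12\sum_j p_j^2+\sum_{i<j}w(x_i-x_j).
\end{equation}
The group $\e^{-\ii tH}$ evolves states with finitely many particles. A gas which fills the space with positive density is not such a state. It is given by a consistent family $\omega$ of density matrices, one for each bounded region. One can remove the particles at distance larger than about $n$ from the origin and let the others evolve, which gives states $\omega^n_t$. The problem of the infinite volume dynamics is to show that $\omega_t^n$ converges on local observables as $n\to\infty$, and that the limits define a one-parameter group.

For spin systems this follows from the Lieb--Robinson bound \cite{LR}. For \eqref{H} it is an old open problem, discussed in \cite[Section 6.3]{BR}, \cite{Sa} and \cite{GNRS}. Velocities and densities are unbounded, so the infinite energy of the gas could conceivably bring particles from infinity to the origin in finite time.

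We solve this problem for $d\le3$ when $w$ is smooth, superstable and of finite range. The initial state can be any \emph{tempered} state. This roughly means that all derivatives of all its correlation functions grow at most linearly in space. The Fermi sea and the equilibrium states of the ideal gases, with or without condensate, are examples. We prove (Theorem \ref{main}) that for every $s$
\[
|\omega_t(A)-\omega^n_t(A)|\le C_s\,n^{-s}\|A\|,
\]
locally uniformly in $t$, for observables $A$ localized in $[-n/2,n/2]^d$. The limit $\omega_t$ is again tempered, and it is the only tempered solution of the von Neumann equation starting at $\omega$. We also obtain the evolution of observables and the limits of multi-time correlation functions (Theorem \ref{heis}).

The main task is to bound the velocities. If they are at most $R$, a ball of radius $R$ contains an energy $O(R^3)$. By superstability the local density, and hence the force, is $O(R^{3/2})$. This only returns the bound $R^{3/2}$ on the velocities, so an estimate of the interaction at fixed time is not enough.

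Our approach resembles an idea used by Bruneau and Derezi\'nski \cite{BD} for quadratic Hamiltonians. There the pair term $v$ may be too large to define an operator. The dynamics is nevertheless implementable under a Hilbert--Schmidt condition on $\int_0^t\e^{\ii\tau h}v\e^{\ii\tau\bar h}\dd\tau$, its integral along the free evolution of the pair. We use no theorem of \cite{BD}, but we too replace the pair interaction by its integral along the free motion. The role of the frequency of the pair is played by its relative velocity. Two such integrals are added to a high moment of the momenta, and one of them is weighted by the energy of the particle which is met. This improves the bound $R$ to $R^{0.98}$. By iteration, velocities and densities in $\omega^n_t$ are smaller than any positive power of $n$. The Lieb--Robinson bound can then be applied.

Let us describe the earlier work. For classical particles out of equilibrium, the dynamics was constructed by Lanford \cite{La} for $d=1$, by Fritz and Dobrushin \cite{FD} for $d=2$, and by Caglioti, Marchioro and Pulvirenti \cite{CMP} for $d=3$. Proposition \ref{energy} is a quantum version of the energy estimate of \cite{FD}. The observation that time averages control the velocities in three dimensions is due to \cite{CMP}, where one follows individual trajectories. We use instead a functional modelled on the interaction Morawetz estimate \cite{CKSTT}. The gain of a power of $R$ removes the need for trajectories and stopping times.

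In the quantum case, Ruelle \cite{Ru} constructed the Green's functions of dilute gases in equilibrium. For fermions, the dynamics has been constructed when the interaction is regularized at high momenta \cite{NT,GNRS,HLS}. Buchholz \cite{Bu} and Siebert \cite{Si} treat unregularized potentials, more general than ours, and also rely on time integrals of the potential. They obtain automorphisms of enlarged $C^*$-algebras, which does not give the convergence of $\omega^n_t$ at positive density. For lattice bosons, moment bounds and truncations have been combined with Lieb--Robinson bounds in \cite{KVS,DLL}, and Proposition \ref{local} follows this scheme. To our knowledge, the limit of $\omega^n_t$ for \eqref{H} out of equilibrium was not known in any dimension.

We do not treat singular potentials or approximations by boxes with walls, and we do not prove that interacting Gibbs states are tempered.

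\section{Fock spaces and states of the infinite gas}

\subsection{Local observables and local energies}

Let $d\in\{1,2,3\}$, $\Lambda_r:=[-r,r]^d$ and $\langle x\rangle:=(1+|x|^2)^{1/2}$. For a configuration $x_1,\dots,x_N$ and $z\in\Z^d$, let $n_z$ be the number of points in $z+[0,1)^d$, and set
\[
x_{ij}:=x_i-x_j,\qquad \Phi_i:=\sum_{j\ne i}w(x_{ij}).
\]
The following assumption is in force throughout.

\begin{assumption}\label{ass}
The potential $w\in C_c^\infty(\R^d)$ is real and even. It is superstable: there are $c,B>0$ such that $\sum_j(B+\Phi_j)\ge c\sum_z n_z^2$ for all finite configurations.
\end{assumption}

This holds for instance if $w=w_1+w_2$ with $w_1,w_2$ continuous, $w_1\ge0$, $w_1(0)>0$ and $w_2$ of positive type.

Let $\cF$ be the bosonic or the fermionic Fock space over $L^2(\R^d)$. For a cube $\Lambda$ one has $\cF\simeq\cF_\Lambda\otimes\cF_{\Lambda^c}$. We denote by $\fA(\Lambda)$ the algebra of bounded operators $A\otimes1$, where $A$ is required to be even in the fermionic case. Algebras of disjoint cubes commute. We set $\fA:=\bigcup_\Lambda\fA(\Lambda)$.

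By a \emph{state} we mean a state on $\fA$ whose restriction to each $\fA(\Lambda)$ is given by a density matrix. It is \emph{finite} if it is given by a density matrix on $\cF$. Fermionic density matrices are taken even. The norm of a functional on $\fA(\Lambda)$ is written $\|\cdot\|_\Lambda$.

For a smooth $f\ge0$, bounded together with its derivatives, let
\[
H(f):=\frac12\sum_j\big(p_j\cdot f(x_j)p_j+f(x_j)\Phi_j\big).
\]
We use the Friedrichs extension of $p\cdot fp$. The potential is bounded on each $N$-particle space, so $H(f)$ is selfadjoint. Fix $0\le\vartheta\in C_c^\infty((-1,1)^d)$ whose translates $\vartheta_z$, $z\in\Z^d$, add up to $1$. The \emph{local energy} $H_z:=H(\vartheta_z)$ is affiliated with $\fA(z+\Lambda_{r_0})$, where $r_0$ depends only on the range of $w$.

Suppose $\omega(H_z^2)<\infty$ and $A\in\fA$. We set $\omega([H_z,A]):=\Tr((H_z\rho)^*A-AH_z\rho)$, where $\rho$ is the density matrix of $\omega$ in a large cube. Its modulus is at most $2\|A\|\,\omega(H_z^2)^{1/2}$.

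\subsection{Tempered states}

For $k\ge0$, $m\ge1$ and $\bz=(z_1,\dots,z_m)\in(\Z^d)^m$, let
\[
S_{k,\bz}:=\sum_{i_1,\dots,i_m\ {\rm distinct}}\ \prod_{l=1}^m
\vartheta_{z_l}(x_{i_l})(1+p_{i_l}^2)^k\vartheta_{z_l}(x_{i_l}).
\]
This positive operator is defined by its closed quadratic form. It is affiliated with $\fA(\Lambda)$ if $\Lambda$ contains the cubes $z_l+\Lambda_1$.

\begin{definition}
A state $\omega$ is tempered if there are constants $C_{m,k}$ such that
\begin{equation}\label{temp}
\omega(S_{k,\bz})\le C_{m,k}\langle\bz\rangle\qquad\text{for all }m,\ k,\ \bz .
\end{equation}
\end{definition}

Fix $\theta\in C_c^\infty((-2,2)^d)$ with $0\le\theta\le1$ and $\theta=1$ on $\Lambda_1$. For $n\ge1$ let $\theta_n:=\theta(\cdot/n)$. We use the usual localization of states, see \cite{Le}. Apply to the density matrix of $\omega$ in $\Lambda_{2n}$ the second quantization of the isometry $u\mapsto\theta_nu\oplus(1-\theta_n^2)^{1/2}u$, take the partial trace over the second factor, and put the vacuum outside $\Lambda_{2n}$. The result is a finite state $\omega^n$.

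It coincides with $\omega$ on $\fA(\Lambda_n)$. Its $m$-particle reduced density matrix is that of $\omega$, multiplied on both sides by $\theta_n^{\otimes m}$. Multiplication by $\theta_n$ is bounded on each Sobolev space uniformly in $n$. Hence, if $\omega$ is tempered, the $\omega^n$ satisfy \eqref{temp} with constants independent of $n$, and $\omega^n(S_{k,\bz})=0$ unless all $z_l\in\Lambda_{2n+1}$. We set
\[
\tau_t(A):=\e^{\ii tH}A\e^{-\ii tH},\qquad \omega^n_t:=\omega^n\circ\tau_t .
\]

\subsection{Phase space representation}

Let $\rho_N$ be the diagonal $N$-particle block of a finite state, viewed as an operator on $L^2(\R^{dN})$. We only use states for which each $\rho_N$ has finite moments of all orders in positions and momenta. This holds for $\omega^n$ when $\omega$ is tempered. It is preserved by the evolution, since the derivatives of $w$ are bounded.

Let $b\ge1$ be a parameter. For a vector or a number $p$, set $[p]:=(b^2+|p|^2)^{1/2}$. Let
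\[
g_{x,p}(y):=(b/\pi)^{d/4}\e^{-b|y-x|^2/2+\ii p\cdot y},
\]
and let $g_\zeta$, $\zeta\in\R^{2dN}$, be the tensor products of these vectors. The densities $(2\pi)^{-dN}\langle g_\zeta|\rho_Ng_\zeta\rangle$ define a probability measure on $\bigsqcup_N\R^{2dN}$, the Husimi measure. We write $\E$ for its expectation and $\Op$ for the Weyl quantization.

A positive function $\mu$ on phase space is a \emph{weight} if, for some $C$ and $s$,
\[
\mu(x',p')\le C\mu(x,p)\,(1+|x-x'|+|p-p'|/b)^s .
\]
We write $a\in S(\mu)$ if $|\partial_x^\alpha\partial_p^\beta a|\le C_{\alpha\beta}b^{-|\beta|}\mu$ for all $\alpha,\beta$. For example $[p]$ is a weight and $p\in S([p])$.

\begin{definition}
Let $a$ and $M$ be functions on $\R^{2dN}$. We write $a\maj M$ if $a$ is a finite sum $\sum_Ia_I$, where $a_I\in S(\mu_I)$, both $a_I$ and $\mu_I$ depend on the same set of at most $l$ particles, and $\sum_I\mu_I\le CM$. The number $l$ and all constants must be independent of $I$, $N$, $b$ and of the parameters $n,R,y,z,\bz$.
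\end{definition}

Such relations can be added and multiplied. No regularity is asked of $M$.

\begin{proposition}\label{husimi}
\begin{itemize}
\item[(i)] If $a\maj M$, then $|\omega(\Op a)-\E a|\le Cb^{-1}\E M$. In particular $|\omega(\Op a)|\le C\,\E M$.
\item[(ii)] If $M$ is itself a sum of weights as above, its expectations for two values of $b$ are comparable, with constants independent of $N$ and of the state.
\end{itemize}
\end{proposition}

\begin{proof}
Marginals of a Husimi measure are the Husimi measures of partial traces. It is thus enough to treat one term $a\in S(\mu)$ on $\R^{2dl}$ and a vector state $\psi$. The argument is standard, see \cite{Ma}.

We have $\E a=\langle\psi|\Op(a*\gamma_b)\psi\rangle$, where $\gamma_b$ is the probability density proportional to $\e^{-b|x|^2-|p|^2/b}$. By Taylor's formula, $r:=b(a-a*\gamma_b)\in S(\mu)$. Use the coordinates $(b^{1/2}x,b^{-1/2}p)$, in which all derivatives of $r$ are $O(\mu)$. The Wigner function of the pair $g_\zeta,g_{\zeta'}$ is a Gaussian centered at $(\zeta+\zeta')/2$ times a plane wave of frequency $|\zeta-\zeta'|$. Integrating by parts, we get for every $s$
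\[
|\langle g_\zeta|\Op(r)g_{\zeta'}\rangle|\le C_s\,\mu(\zeta)^{1/2}\mu(\zeta')^{1/2}\langle\zeta-\zeta'\rangle^{-s}.
\]
The Schur test gives $|\langle\psi|\Op(r)\psi\rangle|\le C\,\E\mu$, which proves (i). For (ii), apply (i) to $\mu*\gamma_{b'}$, which is in $S(\mu)$ with constants depending on $b$ and $b'$.
\end{proof}

If $a$ is a polynomial in the momenta, the Moyal expansion terminates, and
\begin{equation}\label{moyal}
\ii[H,\Op a]=\Op(\dot a+\cM a),\qquad
\cM a=\sum_{j<l}\sum_{|\beta|\ge3}c_\beta\,\partial^\beta w(x_{jl})\,(\partial_{p_j}-\partial_{p_l})^\beta a .
\end{equation}
The $c_\beta$ are numerical constants. The dot is the derivative along the classical flow $\dot x_j=p_j$, $\dot p_j=-\sum_{l\ne j}\nabla w(x_{jl})$.

\section{Bounds on velocities and densities}

\subsection{The a priori estimate}

In this section we fix a tempered state $\omega$ and $T>0$. Constants may depend on $w$, $T$, the $C_{m,k}$ and fixed exponents, but not on $n$, $N$ or $t\in[-T,T]$. Let $\E_t$ be the Husimi expectation of $\omega^n_t$.

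Following the notation of \cite{EKY}, for a function $X\ge0$ on phase space we write $X\prec n^a$ if
\[
\E_tX^q\le C\,n^{aq+\epsilon},\qquad |t|\le T,
\]
for every fixed $q,b\ge1$ and $\epsilon>0$. By Jensen's inequality, it suffices to prove this for arbitrarily large $q$ with $\epsilon$ replaced by a constant independent of $q$. These relations can be multiplied. If $X\prec n^a$ and $a'>a$, the event $X>n^{a'}$ has probability $O(n^{-\infty})$, that is $O(n^{-s})$ for all $s$.

Let $\nu(x):=\langle x\rangle^{-10}$, $\nu_{ij}:=\nu(x_{ij})$, and
\[
N_i:=\sum_j\nu_{ij},\qquad N_*:=\max_iN_i,\qquad p_*:=\max_i\,[p_i].
\]
Note that $N_*$ is comparable to $\max_zn_z$ and to $\sup_y\sum_j\nu(x_j-y)$. Moreover $\Phi_i\maj N_i$ and $\dot p_i\maj N_i$.

\begin{theorem}\label{apriori}
One has $p_*\prec1$ and $N_*\prec1$.
\end{theorem}

\begin{corollary}\label{moments}
Let $X$ be $S_{k,\bz}$ or $H_z^2$, and let $q\ge1$ be an integer. Then $\omega^n_t(X^q)\le Cn$, uniformly in $\bz$, $z$ and $|t|\le T$. Moreover $\omega(H_z^{2q})\le C\langle z\rangle$.
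\end{corollary}

\begin{proof}
The operator $X^q$ is a sum of differential operators of bounded order, each involving a bounded number of particles. On the support of their coefficients, each of these particles is within a bounded distance of $z$, or of one of the $z_l$. So the Weyl symbol of $X^q$ is $\maj(N_*p_*)^{q'}$ for some $q'$, and Proposition \ref{husimi} applies. For the last claim take $t=0$ and $n=|z|+r_0$.
\end{proof}

We first check the theorem at the initial time.

\begin{lemma}\label{initial}
At $t=0$ one has $p_*\prec1$, $N_*\prec1$ and $N\prec n^d$.
\end{lemma}

\begin{proof}
For $x\in z+[0,1)^d$, decomposing $u=\sum_{z'}\vartheta_{z'}u$ gives
\[
\int[p]^{2k}|\langle g_{x,p}|u\rangle|^2\dd p\le C\|g_{x,0}u\|_{H^k}^2
\le C\sum_{z'}\e^{-|z-z'|}\|\vartheta_{z'}u\|^2_{H^k}.
\]
Taking tensor products and using \eqref{temp} for $\omega^n$, we get
\[
\E_0\sum_{i_1,\dots,i_m\ {\rm distinct}}\ \prod_{l}1_{z_l+[0,1)^d}(x_{i_l})[p_{i_l}]^{2k}
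\le Cn\prod_l\sum_{z'\in\Lambda_{2n+1}}\e^{-|z_l-z'|}.
\]
Hence $\E_0\sum_j[p_j]^{2k}$ and $\E_0\sum_zn_z^m$ are $O(n^{d+1})$, and $\E_0N^m=O(n^{dm+1})$, for all $k$ and $m$.
\end{proof}

\subsection{Energy in a large ball}

We need a weighted form of superstability.

\begin{lemma}\label{super}
There are $\epsilon_0\in(0,1)$ and $c>0$ with the following property. If $\eta>0$ satisfies $|\nabla\log\eta|\le\epsilon_0$ and $\eta(x)\le8\eta(y)\langle x-y\rangle^6$, then
\[
\sum_j\eta(x_j)(B+\Phi_j)\ge c\sum_j\eta(x_j)N_j .
\]
\end{lemma}

\begin{proof}
Write $\eta_j=\eta(x_j)$. Since $2n_zn_{z'}\le n_z^2+n_{z'}^2$ and $\sum_z\nu(z)\langle z\rangle^6<\infty$, we have $\sum_j\eta_jN_j\le C\sum_z\eta(z)n_z^2$. Apply Assumption \ref{ass} to the points with $\eta_j>s$ and integrate over $s>0$. This yields
\[
B\sum_j\eta_j+\sum_{j\ne l}\min(\eta_j,\eta_l)\,w(x_{jl})\ge c\sum_z\eta(z)n_z^2 .
\]
Replacing $\min(\eta_j,\eta_l)$ by $\eta_j$ costs at most $C\epsilon_0\sum_j\eta_jN_j$, which is absorbed if $\epsilon_0$ is small.
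\end{proof}

Set $\ell:=3/\epsilon_0$. From now on $R\ge\ell$, $b^2\ge2B$ and $\chi(x):=\langle x/R\rangle^{-4}$. Define
\[
e_j:=[p_j]^2+\Phi_j,\qquad \bar e_j:=[p_j]^2+N_j,
\]
\[
E(y):=\sum_j\chi(x_j-y)e_j,\qquad \bar E(y):=\sum_j\chi(x_j-y)\bar e_j,
\]
\[
E_*:=\sup_y\bar E(y),\qquad E_{\rm tot}:=\sum_j\bar e_j .
\]
Then $E(y)\maj\bar E(y)$. By Lemma \ref{super}, $E(y)\ge c\bar E(y)$ with $c$ independent of $b$. Since $n_z^2\le C\bar E(z)$,
\begin{equation}\label{NE}
N_*^2\le CE_* .
\end{equation}
We have $\dot e_j=-\sum_{l\ne j}\nabla w(x_{jl})\cdot(p_j+p_l)$. As $\nabla w$ is odd, for any numbers $f_j$,
\begin{equation}\label{flux}
\sum_jf_j\dot e_j=-\sum_{j\ne l}(f_j-f_l)\,\nabla w(x_{jl})\cdot p_j .
\end{equation}

\begin{proposition}\label{energy}
\begin{itemize}
\item[(i)] $E_{\rm tot}\prec n^d$.
\item[(ii)] If $p_*\prec n^a$ and $R=n^{a'}$ with $a'>a\ge0$, then $E_*\prec R^d$.
\end{itemize}
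\end{proposition}

\begin{proof}
Fix $y$ and an integer $q\ge2$, and write $\chi_j=\chi(x_j-y)$. All derivatives of $\chi$ are $O(\chi/R)$. So \eqref{flux} gives $\dot E\maj R^{-1}p_*\bar E$.

Since $E$ is quadratic in the momenta, at least two factors are differentiated in each term of $\cM(E^q)$. In the terms of the pair $(j,l)$, a differentiated factor is $\maj\chi_j[p_j]+\chi_l[p_l]$, and this is at most $\bar E$. Therefore
\[
\cM(E^q)\maj\bar E^{q-2}\sum_j\chi_jN_j\,\chi_j[p_j]^2\le\bar E^q .
\]
Let $u(t):=\omega^n_t(\Op E^q)$. If $b$ is large, depending on $q$, Proposition \ref{husimi} shows that $u(t)$ is comparable to $\E_t\bar E^q$. By \eqref{moyal},
\begin{equation}\label{gron}
|u'(t)|\le C\,\E_t\big((1+p_*/R)\bar E^q\big)\le Cu(t)+C\,\E_t\big(1_{p_*>R}\,p_*\bar E^q\big).
\end{equation}
This holds on each $N$-particle space, where all terms are finite, with constants independent of $N$. We apply Gronwall's lemma there and then sum over $N$.

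For (i) take $\chi=1$, that is $R=\infty$. The last term of \eqref{gron} is then absent, and at $t=0$ we have $E_{\rm tot}\le N(p_*^2+N_*)\prec n^d$.

In view of (i), we may assume in (ii) that $n$ is large. We integrate over $y$ and use
\[
cE_*^q\le\int\bar E(y)^q\dd y\le CR^dE_{\rm tot}E_*^{q-1}.
\]
By (i) and the hypothesis, the integral of the last term of \eqref{gron} is $O(n^{-\infty})$. At $t=0$ we have $E_*\le CR^dN_*(p_*^2+N_*)\prec R^d$. Hence $\E_t\int\bar E(y)^q\dd y\le Cn^{d+1}R^{dq}$.

In both cases, Proposition \ref{husimi}(ii) transfers the bound to every other value of $b$.
\end{proof}

\subsection{The time integrated pair interaction}

Fix an integer $k\ge3$. We write $v_{ij}:=p_i-p_j$ and $\chi_{ij}:=\chi(x_{ij})$, and denote the components of a vector by a superscript $\alpha$. Let
\[
\sigma(u):=\arctan(u/\ell),\qquad \psi^\alpha(x):=\chi(x)\sigma(x^\alpha),\qquad \eta^\alpha(x):=\chi(x)\sigma'(x^\alpha).
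\]
Each $\eta^\alpha$ satisfies the hypotheses of Lemma \ref{super}, and $c\nu\le\eta^\alpha\le\chi$. We introduce
\begin{align*}
F&:=\sum_i\big([p_i]^{2k}+2k[p_i]^{2k-2}\Phi_i\big),\\
G&:=\sum_i[p_i]^{2k-4}G_i,\qquad G_i:=\sum_je_j\,\psi(x_{ij})\cdot v_{ij}.
\end{align*}
These contain the two time integrals mentioned in the introduction. Indeed, along the free relative motion $x+sv$, the function $w$ is a primitive of $v\cdot\nabla w$, and $v^\alpha\sigma$ is a primitive of $(v^\alpha)^2\sigma'$. The first one cancels the leading term in the derivative of $[p_i]^{2k}$. The second one will control the remainder through
\[
Q_i:=\sum_{j,\alpha}\eta^\alpha(x_{ij})\,e_j\,(v_{ij}^\alpha)^2,\qquad
\bar Q_i:=\sum_{j,\alpha}\eta^\alpha(x_{ij})\,\bar e_j\,[v_{ij}^\alpha]^2 .
\]
Clearly $Q_i\maj\bar Q_i$. All these functions are bounded by powers of $E_{\rm tot}$, so the expectations below are finite.

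\begin{lemma}\label{lemF}
One has
\[
\dot F+\cM F\maj\sum_i[p_i]^{2k}\Big(\frac{\bar Q_i^{3/4}}{[p_i]^{7/2}}
+\frac{(E_*\bar Q_i)^{1/2}}{[p_i]^4}+\frac{\bar Q_i}{[p_i]^5}+\frac{E_*^2}{[p_i]^7}\Big).
\]
\end{lemma}

\begin{proof}
Let $U(p,p'):=[p]^{2k-2}p'-[p']^{2k-2}p$. After symmetrization in $i,j$,
\[
\dot F=-k\sum_{i\ne j}\nabla w(x_{ij})\cdot U(p_i,p_j)+2k(2k-2)\sum_i[p_i]^{2k-4}(p_i\cdot\dot p_i)\Phi_i .
\]
The last sum and $\cM F$ are $\maj\sum_i[p_i]^{2k-3}N_i^2$.

We claim that $U\in S(\mu)$ for the weight
\[
\mu:=[p-p']\,\big([p]^{2k-3}[p']+[p']^{2k-3}[p]\big).
\]
By symmetry, suppose $[p']\le[p]$. Since $[p]\le2\max([p'],[p-p'])$,
\[
2\mu\ge[p]^{2k-2}\min([p'],[p-p'])\ge b\,[p]^{2k-2}.
\]
Now $|U|\le2[p]^{2k-2}[p']$, and $|U|\le C[p]^{2k-2}|p-p'|$ because $U(p,p)=0$. For $|\beta|\ge1$ we have $|\partial^\beta U|\le Cb^{1-|\beta|}[p]^{2k-2}$. This proves the claim. By the Schwarz inequality, $\sum_j\nu_{ij}[p_j][v_{ij}]\le C(N_i\bar Q_i)^{1/2}$. Hence
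\begin{equation}\label{Fdot}
\dot F+\cM F\maj\sum_i[p_i]^{2k-3}\big((N_i\bar Q_i)^{1/2}+N_i^2\big).
\end{equation}

It remains to estimate $N_i$. Let $J$ be the set of $j$ with $[p_j]<[p_i]/2$. The other indices contribute at most $4E_*/[p_i]^2$ to $N_i$. For $j\in J$ we have $[v_{ij}]\ge[p_i]/2$. Since $\min(\nu_{ij},\nu_{il})\le C\nu_{jl}$,
\[
\Big(\sum_{j\in J}\nu_{ij}\Big)^2\le C\sum_{j\in J}\nu_{ij}N_j\le C\bar Q_i/[p_i]^2 .
\]
Thus $N_i\le C(E_*[p_i]^{-2}+\bar Q_i^{1/2}[p_i]^{-1})$, which we insert in \eqref{Fdot}.
\end{proof}

\begin{lemma}\label{lemG}
Let $Z:=p_*E_*(N_*+p_*)(1+p_*/R)$. If $b$ is large enough, depending on $k$, there are $c,C>0$ such that
\[
\frac{\dd}{\dd t}\,\omega^n_t(\Op G)\ge\E_t\sum_i\big(c\,[p_i]^{2k-4}\bar Q_i-C[p_i]^{2k-5}Z\big).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{Qlow}
Q_i\ge c_1\bar Q_i-Cb^2N_*E_*,
\end{equation}
with $c_1>0$ independent of $b$. Fix $i$ and $\alpha$, and write $\eta_j=\eta^\alpha(x_{ij})$ and $u_j=p_j^\alpha$. Note that $\sum_j\eta_jN_ju_j^2\le N_*E_*$. By Lemma \ref{super},
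\begin{align*}
\sum_j\eta_j(B+\Phi_j)(u_i-u_j)^2
&\ge c\,u_i^2\sum_j\eta_jN_j-C\sum_j\eta_jN_j(|u_iu_j|+u_j^2)\\
&\ge\frac c4\sum_j\eta_jN_j(u_i-u_j)^2-C'N_*E_* .
\end{align*}
Together with $[p_j]^2-B\ge[p_j]^2/2$ and $\sum_j\eta_j\bar e_j\le E_*$, this gives \eqref{Qlow}.

Next, with $\psi_{ij}:=\psi(x_{ij})$,
\begin{align*}
\dot G_i-Q_i={}&\sum_{j,\alpha}e_j\,(v_{ij}\cdot\nabla\chi(x_{ij}))\,\sigma(x_{ij}^\alpha)v_{ij}^\alpha
+\sum_je_j\,\psi_{ij}\cdot(\dot p_i-\dot p_j)\\
&-\sum_j\dot e_j\,\psi_{ij}\cdot p_j+\sum_j\dot e_j\,\psi_{ij}\cdot p_i .
\end{align*}
The first sum is $\maj p_*^2E_*/R$ and the second is $\maj N_*E_*$. On the support of $w(x_{jl})$ the weights $\chi_{ij}$ and $\chi_{il}$ are comparable. So the third sum is
\[
\maj\sum_{j\ne l}\nu_{jl}\big(\chi_{ij}[p_j]^2+\chi_{il}[p_l]^2\big)\le2N_*E_* .
\]
In the fourth sum we use the conservation law \eqref{flux}. All derivatives of $\psi^\alpha$ of order at least one are $O(\eta^\alpha+\chi/R)$. Therefore this sum is
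\[
\maj\sum_{j,\alpha}[p_i^\alpha]\big(\eta^\alpha(x_{ij})+\chi_{ij}/R\big)N_j[p_j].
\]
We use $[p_i^\alpha]\le[v_{ij}^\alpha]+[p_j]$ and the Schwarz inequality to bound it by a constant times $(\bar Q_iN_*E_*)^{1/2}+(1+p_*/R)N_*E_*$. As $p_*\ge[p_i]$, we have shown that
\[
\dot G_i-Q_i\maj(\bar Q_iN_*E_*)^{1/2}+Z/[p_i].
\]
Since $G_i\maj p_*E_*$, the derivative of the factor $[p_i]^{2k-4}$ produces a term which is $\maj[p_i]^{2k-5}Z$.

Finally consider $\cM G$. The term $[p_i]^{2k-4}e_j\psi_{ij}\cdot v_{ij}$ depends on no momenta other than $p_i$ and $p_j$. So only pairs which meet $\{i,j\}$ contribute in \eqref{moyal}, and summing over them gives a factor $N_i+N_j$. Of the three or more derivatives, at most two can fall on $e_j$. Thus one falls on $[p_i]^{2k-4}$ or on $v_{ij}$. In both cases the result is $\maj[p_i]^{2k-5}p_*\chi_{ij}\bar e_j$. Altogether,
\[
\dot G+\cM G-\sum_i[p_i]^{2k-4}Q_i\maj\sum_i[p_i]^{2k-4}\big((\bar Q_iN_*E_*)^{1/2}+Z/[p_i]\big).
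\]
By Proposition \ref{husimi}, the derivative in the statement is at least
\[
\E_t\sum_i[p_i]^{2k-4}\big(Q_i-Cb^{-1}\bar Q_i-C(\bar Q_iN_*E_*)^{1/2}-CZ/[p_i]\big),
\]
with $C$ independent of $b$. We use \eqref{Qlow}, choose $b\ge2C/c_1$, and apply Young's inequality.
\end{proof}

\begin{proposition}\label{gain}
Let $0<a\le3/2$. If $p_*\prec n^a$, then $p_*\prec n^{0.99a}$.
\end{proposition}

\begin{proof}
We may assume that $n$ is large. Let $R:=n^{1.01a}$ and $V:=R^{0.98}$, so that $V\le n^{0.99a}$. By Proposition \ref{energy}, the event
\[
\mathcal G:=\{p_*\le R,\quad E_*\le R^{3.01},\quad E_{\rm tot}\le n^4\}
\]
has probability $1-O(n^{-\infty})$. On $\mathcal G$ we have, by \eqref{NE},
\begin{equation}\label{good}
E_*\le V^{10/3},\quad N_*=o(V^2),\quad p_*E_*=o(V^{14/3}),\quad Z\le CR^{5.515}\le CV^{17/3}.
\end{equation}

Let $t\ge0$ and $u(t):=\omega^n_t\big(\Op(F-V^{-2/3}G)\big)$. By Proposition \ref{husimi} and Lemmas \ref{lemF} and \ref{lemG},
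\[
u(t)\ge\E_t\sum_i[p_i]^{2k}L_i,\qquad u'(t)\le\E_t\sum_i[p_i]^{2k}M_i,
\]
where, with $\lambda=[p_i]$,
\begin{align*}
L_i&=1-C\big(b^{-1}+\lambda^{-2}N_*+V^{-2/3}\lambda^{-4}p_*E_*\big),\\
M_i&=C\Big(\frac{\bar Q_i^{3/4}}{\lambda^{7/2}}+\frac{(E_*\bar Q_i)^{1/2}}{\lambda^4}+\frac{\bar Q_i}{\lambda^5}+\frac{E_*^2}{\lambda^7}+\frac{Z}{V^{2/3}\lambda^5}\Big)-\frac{c\,\bar Q_i}{V^{2/3}\lambda^4}.
\end{align*}
The constant in $L_i$ does not depend on $b$, and we fix $b$ so large that $C/b\le1/4$ there.

Suppose that $\mathcal G$ holds and $[p_i]\ge V$. Then $L_i\ge1/2$ by \eqref{good}. With $X:=\lambda^{-14/3}\bar Q_i$, we also get
\[
M_i\le C\big(X^{3/4}+X^{1/2}+V^{-1/3}X+1\big)-cX\le C' .
\]
In all cases, $N$, $|L_i|$ and $|M_i|$ are bounded by a constant times a power of $E_{\rm tot}$ which does not depend on $k$. So on $\mathcal G$ the indices with $[p_i]<V$ contribute $O(n^{C_0}V^{2k})$, with $C_0$ independent of $k$. The complement of $\mathcal G$ contributes $O(n^{-\infty})$. Hence
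\[
\E_t\sum_i[p_i]^{2k}\le2u(t)+Cn^{C_0}V^{2k},\qquad u'(t)\le Cu(t)+Cn^{C_0}V^{2k}.
\]
By Lemma \ref{initial}, $|u(0)|\le Cn^{C_0}$ if $C_0$ is large enough, independently of $k$. Gronwall's lemma gives $\E_t\sum_i[p_i]^{2k}\le Cn^{C_0}V^{2k}$.

For $t\le0$ one uses $F+V^{-2/3}G$ in the same way. By Proposition \ref{husimi}(ii) the bound holds for every $b$. Since $k$ is arbitrary, $p_*\prec V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
We have $p_*^2\le E_{\rm tot}\prec n^3$. Applying Proposition \ref{gain} finitely many times, we get $p_*\prec n^a$ for any given $a>0$. Hence $p_*\prec1$. Proposition \ref{energy}(ii) and \eqref{NE} then give $N_*\prec n^a$ for every $a>0$.
\end{proof}

\section{Dynamics of the infinite gas}

\subsection{Evolution of states}

\begin{definition}
A family of states $(\omega_t)_{t\in\R}$ is a solution of the von Neumann equation if $\omega_t(H_z^2)$ is locally bounded in $t$ for each $z$, and
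\begin{equation}\label{vN}
\frac{\dd}{\dd t}\,\omega_t(A)=\ii\sum_z\omega_t([H_z,A]),\qquad A\in\fA .
\end{equation}
It is a tempered solution if moreover \eqref{temp} holds uniformly on bounded time intervals.
\end{definition}

Only finitely many terms in \eqref{vN} are nonzero. For $n\ge1$ we introduce the bounded operators
\[
h_z:=H_z\,1(|H_z|\le\sqrt n),\qquad H^{(n)}:=\sum_{z+\Lambda_{r_0}\subset\Lambda_n}h_z\in\fA(\Lambda_n),
\]
and we set $\tau^n_t(A):=\e^{\ii tH^{(n)}}A\e^{-\ii tH^{(n)}}$.

\begin{theorem}\label{main}
Let $d\le3$, suppose that Assumption \ref{ass} holds, and let $\omega$ be a tempered state.
\begin{itemize}
\item[(i)] There is exactly one tempered solution with $\omega_0=\omega$. The maps $\omega\mapsto\omega_t$ form a one-parameter group on the set of tempered states.
\item[(ii)] For all $s,T>0$, $|t|\le T$ and $n\ge1$,
\begin{equation}\label{rate}
\|\omega_t-\omega^n_t\|_{\Lambda_{n/2}}+\|\omega_t-\omega\circ\tau^n_t\|_{\Lambda_{n/2}}\le C_sn^{-s}.
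\end{equation}
The constants $C_s$, and the constants in \eqref{temp} for $\omega_t$, depend on $\omega$ only through its constants $C_{m,k}$.
\item[(iii)] If $\omega$ is finite, then $\omega_t=\omega\circ\tau_t$.
\item[(iv)] If states $\omega^{(j)}$ satisfy \eqref{temp} uniformly in $j$ and converge to $\omega$ pointwise on $\fA$, then $\omega^{(j)}_t\to\omega_t$ pointwise on $\fA$.
\end{itemize}
\end{theorem}

By (iii) and (iv), the limit is the same for every uniformly tempered approximation by finite states. The proof rests on the following locality estimate.

\begin{proposition}\label{local}
Let $(\omega_t)$ be a solution such that $\omega_t(H_z^{2q})\le C_qn$ for all $q$, all $z\in\Lambda_{2n}$ and $|t|\le T$. Then
\[
\|\omega_t-\omega_0\circ\tau^n_t\|_{\Lambda_{n/2}}=O(n^{-\infty}),\qquad|t|\le T,
\]
with constants depending only on $w$, $T$ and the $C_q$.
\end{proposition}

\begin{proof}
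We may assume that $n\ge8r_0$. Let $A\in\fA(\Lambda_{n/2})$ with $\|A\|\le1$, and let $A_s:=\tau^n_{t-s}(A)\in\fA(\Lambda_n)$. Let $I$ be the set of $z$ such that $z+\Lambda_{r_0}$ meets $\Lambda_n$. Let $I'$ be the set of $z\in I$ for which this cube is not contained in $\Lambda_n$. Since $A_s$ is norm differentiable,
\[
\frac{\dd}{\dd s}\,\omega_s(A_s)=\ii\sum_{z\in I}\omega_s([H_z-h_z,A_s])+\ii\sum_{z\in I'}\omega_s([h_z,A_s]).
\]
We have $(H_z-h_z)^2\le n^{-q}H_z^{2q+2}$ for every $q$. So the first sum is $O(n^{-\infty})$.

For the second sum we recall the argument of \cite{LR}. Let $c_z(s):=\|[\tau^n_s(h_z),A]\|$. The Jacobi identity gives
\[
c_z(s)\le c_z(0)+2\sqrt n\sum_{|z'-z|_\infty\le2r_0}\Big|\int_0^sc_{z'}(u)\,\dd u\Big| .
\]
Moreover $c_z\le2\sqrt n$, and $c_z(0)=0$ unless $z+\Lambda_{r_0}$ meets $\Lambda_{n/2}$. By iteration, for $z\in I'$ and $|s|\le T$,
\[
c_z(s)\le2\sqrt n\sum_{j\ge cn}\frac{(CT\sqrt n)^j}{j!}\le2\sqrt n\,\e^{\e CT\sqrt n-cn}.
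\]
Since $\|[h_z,A_s]\|=c_z(s-t)$, the second sum is also $O(n^{-\infty})$. It remains to integrate from $0$ to $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each family $(\omega^n_t)$ is a solution. Indeed, $\omega^n_t(H^2)<\infty$ by Propositions \ref{husimi} and \ref{energy}(i). Given $A\in\fA$ and a large finite set $I$, we can write $H=\sum_{z\in I}H_z+H(1-\sum_{z\in I}\vartheta_z)$ on smooth vectors, and the last operator commutes with $A$.

Let $n\le n'\le2n$. By Corollary \ref{moments}, Proposition \ref{local} applies at the scale $n$ to both $\omega^n_t$ and $\omega^{n'}_t$. The two initial states agree with $\omega$ on $\fA(\Lambda_n)$. Hence
\begin{equation}\label{cauchy}
\|\omega^{n'}_t-\omega^n_t\|_{\Lambda_{n/2}}+\|\omega^n_t-\omega\circ\tau_t^n\|_{\Lambda_{n/2}}=O(n^{-\infty}).
\end{equation}
Summing over dyadic scales, we see that $\omega^n_t$ converges in norm on each $\fA(\Lambda)$, uniformly for $|t|\le T$. The limit $\omega_t$ is a state and satisfies \eqref{rate}.

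We now show that it is tempered. Let $X=S_{k,\bz}$ and $n_0:=2(|\bz|+1)$. For $n\ge n_0$, the operator $X$ is affiliated with $\fA(\Lambda_{n/2})$. Splitting its spectrum at $n^2$, and using \eqref{cauchy} and Corollary \ref{moments}, we get
\[
|\omega^{2n}_t(X)-\omega^n_t(X)|\le n^2\|\omega^{2n}_t-\omega^n_t\|_{\Lambda_{n/2}}+n^{-2}(\omega^{2n}_t+\omega^n_t)(X^2)\le C/n .
\]
Since $\omega_t^{n_0}(X)\le Cn_0$, it follows that $\omega^n_t(X)\le C\langle\bz\rangle$ along the sequence $n=2^jn_0$. By lower semicontinuity, $\omega_t(X)\le C\langle\bz\rangle$.

The same argument with $X=H_z^4$ shows that, for fixed $z$, $\omega^n_t(H_z^4)$ is bounded along $n=2^j$. So in $\omega^n_t([H_z,A])$ we may replace $H_z$ by a bounded function of $H_z$, with an error which is small uniformly in $j$ and $t$. Hence the right-hand side of \eqref{vN} converges uniformly on $[-T,T]$, and $(\omega_t)$ is a tempered solution.

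Conversely, by the last claim of Corollary \ref{moments}, every tempered solution satisfies the hypothesis of Proposition \ref{local} for all $n$. It is therefore given by $\omega_t(A)=\lim_n\omega_0(\tau^n_t(A))$. This proves uniqueness, and the group law follows. We have obtained (i) and (ii).

The second quantized isometries which define $\omega^n$ converge strongly to $\Psi\mapsto\Psi\otimes\Omega$, where $\Omega$ is the vacuum. So if $\omega$ is finite, $\omega^n\to\omega$ in trace norm, which gives (iii). Finally, (iv) follows from the bound on the second term of \eqref{rate}, which is uniform in $j$.
\end{proof}

\subsection{Evolution of observables}

For bosons, let $\fA_0$ be the span of the Weyl operators $W(f)$ with $f\in C_c^\infty(\R^d)$. For fermions, let $\fA_0$ be the algebra of even polynomials in $a(f)$ and $a^*(f)$ with $f\in C_c^\infty(\R^d)$. In both cases $\fA_0\cap\fA(\Lambda)$ is strongly dense in $\fA(\Lambda)$.

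\begin{theorem}\label{heis}
Let $\omega$ be a tempered state, with GNS representation $\pi_\omega$ and cyclic vector $\Omega_\omega$. For $A\in\fA_0$ and $t\in\R$ the strong limit
\[
\alpha_t(A):=\lim_{n\to\infty}\pi_\omega(\tau^n_t(A))\in\pi_\omega(\fA)''
\]
exists. For $A_1,\dots,A_l\in\fA_0$ and $t_1,\dots,t_l\in\R$,
\[
\lim_{r\to\infty}\omega^r\big(\tau_{t_1}(A_1)\cdots\tau_{t_l}(A_l)\big)
=\langle\Omega_\omega|\alpha_{t_1}(A_1)\cdots\alpha_{t_l}(A_l)\Omega_\omega\rangle .
\]
\end{theorem}

\begin{proof}
Consider Hilbert--Schmidt operators $\Xi$ on $\cF$, even in the fermionic case. Call a family of them tempered if it is bounded and the functionals $\langle\Xi|\cdot\,\Xi\rangle$ satisfy \eqref{temp} uniformly. The estimates of Theorem \ref{main} hold for such functionals, as one sees by adding the vacuum state and normalizing.

Sums of tempered families are tempered. By Theorem \ref{main}, multiplication by $\e^{-\ii tH}$ preserves this property. So does multiplication by a fixed $A\in\fA_0$. Indeed, $\langle\Xi|S_{k,\bz}\Xi\rangle^{1/2}$ is the norm in $H^k(\R^d)^{\otimes m}$ of the Hilbert--Schmidt valued function
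\[
\vartheta_{z_1}(y_1)\cdots\vartheta_{z_m}(y_m)\,a(y_1)\cdots a(y_m)\Xi .
\]
Moving the $a(y_j)$ through $A$ produces finitely many terms in which some of them are replaced by test functions, with a bounded operator on the left.

Let $A\in\fA_0$ and $D:=\tau_t(A)-\tau^n_t(A)$. By \eqref{rate} and polarization, $\langle\Xi'|D\Xi\rangle=O(n^{-\infty})$ uniformly on tempered families. Since $\tau_t(A)\Xi$ is tempered,
\begin{equation}\label{strong}
\|D\Xi\|_2^2=2\operatorname{Re}\langle\tau_t(A)\Xi|D\Xi\rangle-\langle\Xi|(\tau_t-\tau^n_t)(A^*A)\Xi\rangle=O(n^{-\infty}).
\end{equation}
Let $\Xi_r$ be the square root of the density matrix of $\omega^r$. We apply \eqref{strong} to $A'\Xi_r$, where $A'\in\fA_0$. For $n'\ge n$ and $r$ large,
\[
\big\|\pi_\omega\big(\tau^n_t(A)-\tau^{n'}_t(A)\big)\pi_\omega(A')\Omega_\omega\big\|
=\big\|\big(\tau^n_t(A)-\tau^{n'}_t(A)\big)A'\Xi_r\big\|_2=O(n^{-\infty}).
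\]
The vectors $\pi_\omega(A')\Omega_\omega$ are dense, so the strong limit exists.

Finally, each family $\tau_{t_{j+1}}(A_{j+1})\cdots\tau_{t_l}(A_l)\Xi_r$ is tempered. By \eqref{strong} we can replace the $\tau_{t_j}$ by $\tau^n_{t_j}$ from left to right, with an error $O(n^{-\infty})$ which is uniform in $r$. For large $r$ we can then replace $\omega^r$ by $\omega$. Letting $n\to\infty$ ends the proof.
\end{proof}

\section{An example: quasi-free initial states}

Let $\omega$ be a quasi-free state, possibly with a nonzero mean in the bosonic case. Suppose that the functions
\[
\omega(a(x)),\qquad\omega(a^*(y)a(x)),\qquad\omega(a(y)a(x))
\]
are smooth and bounded together with all their derivatives. Such a state has a finite local density, so it is locally given by density matrices \cite[Section 5.2]{BR}.

\begin{corollary}
The state $\omega$ is tempered. For all $q$ and $T$, its evolution under the interacting dynamics satisfies
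\[
\sup_{|t|\le T}\ \sup_{z\in\Z^d}\ \omega_t(H_z^{2q})<\infty .
\]
\end{corollary}

\begin{proof}
By Wick's theorem, the normal ordered correlation functions of $\omega$ are bounded together with their derivatives. So $\omega(S_{k,\bz})$ is bounded in $\bz$, and all lattice translates of $\omega$ satisfy \eqref{temp} with the same constants. By uniqueness, the evolution commutes with lattice translations. It remains to apply Theorem \ref{main}(ii) to the translates, and then Corollary \ref{moments} at $z=0$.
\end{proof}

This covers the gauge invariant states with $\omega(a^*(y)a(x))=\int\e^{\ii k\cdot(x-y)}\varrho(k)\,\dd k$, where $\varrho$ has finite moments of all orders. The Fermi sea and the ideal gases at positive temperature are of this kind, and a Bose condensate is added by taking a constant mean. Hence each of these gases has a well defined evolution for all times after the interaction $w$ is switched on, whatever the density and the strength of $w$.

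\begin{thebibliography}{CKSTT}

\bibitem[BR]{BR} O. Bratteli, D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem[BD]{BD} L. Bruneau, J. Derezi\'nski, Bogoliubov Hamiltonians and one-parameter groups of Bogoliubov transformations, \emph{J. Math. Phys.} 48 (2007), 022101.

\bibitem[Bu]{Bu} D. Buchholz, The resolvent algebra of non-relativistic Bose fields: observables, dynamics and states, \emph{Commun. Math. Phys.} 362 (2018), 949--981.

\bibitem[CMP]{CMP} E. Caglioti, C. Marchioro, M. Pulvirenti, Non-equilibrium dynamics of three-dimensional infinite particle systems, \emph{Commun. Math. Phys.} 215 (2000), 25--43.

\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, \emph{Comm. Pure Appl. Math.} 57 (2004), 987--1014.

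\bibitem[DLL]{DLL} A. Deuchert, J. Lampart, M. Lemm, Dynamics and equilibrium states of infinite systems of lattice bosons, preprint, 2025.

\bibitem[EKY]{EKY} L. Erd\H{o}s, A. Knowles, H.-T. Yau, Averaging fluctuations in resolvents of random band matrices, \emph{Ann. Henri Poincar\'e} 14 (2013), 1837--1926.

\bibitem[FD]{FD} J. Fritz, R. L. Dobrushin, Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction, \emph{Commun. Math. Phys.} 57 (1977), 67--81.

\bibitem[GNRS]{GNRS} M. Gebert, B. Nachtergaele, J. Reschke, R. Sims, Lieb--Robinson bounds and strongly continuous dynamics for a class of many-body fermion systems in $\R^d$, \emph{Ann. Henri Poincar\'e} 21 (2020), 3609--3637.

\bibitem[HLS]{HLS} B. Hinrichs, M. Lemm, O. Siebert, On Lieb--Robinson bounds for a class of continuum fermions, arXiv:2310.17736.

\bibitem[KVS]{KVS} T. Kuwahara, T. V. Vu, K. Saito, Effective light cone and digital quantum simulation of interacting bosons, \emph{Nat. Commun.} 15 (2024), 2520.

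\bibitem[La]{La} O. E. Lanford, The classical mechanics of one-dimensional systems of infinitely many particles I, \emph{Commun. Math. Phys.} 9 (1968), 176--191.

\bibitem[Le]{Le} M. Lewin, Geometric methods for nonlinear many-body quantum systems, \emph{J. Funct. Anal.} 260 (2011), 3535--3595.

\bibitem[LR]{LR} E. H. Lieb, D. W. Robinson, The finite group velocity of quantum spin systems, \emph{Commun. Math. Phys.} 28 (1972), 251--257.

\bibitem[Ma]{Ma} A. Martinez, \emph{An Introduction to Semiclassical and Microlocal Analysis}, Springer, 2002.

\bibitem[NT]{NT} H. Narnhofer, W. Thirring, Quantum field theories with Galilei-invariant interactions, \emph{Phys. Rev. Lett.} 64 (1990), 1863--1866.

\bibitem[Ru]{Ru} D. Ruelle, Analyticity of Green's functions of dilute quantum gases, \emph{J. Math. Phys.} 12 (1971), 901--903.

\bibitem[Sa]{Sa} S. Sakai, \emph{Operator Algebras in Dynamical Systems}, Cambridge University Press, 1991.

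\bibitem[Si]{Si} O. Siebert, On the thermodynamic limit of interacting fermions in the continuum, arXiv:2409.10495.

\end{thebibliography}

\end{document}
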